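\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\JS}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sq}{\mathsf q}
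\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}

\title[A Morita class without regular masas or groupoid models]{A Morita class of simple nuclear $C^*$-algebras without regular masas or \'etale groupoid models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simple unital AH algebra $A$ with a unique trace such that no separable $C^*$-algebra Morita equivalent to $A$, or to a finite tensor power of $A$, is generated by weighted partial permutations of an orthonormal basis. None of these algebras has a regular maximal abelian subalgebra. None is the $C^*$-algebra of a twisted \'etale groupoid, Hausdorff or not, and none is a crossed product of a type~I algebra by a discrete group. The obstruction comes from the Sullivan conjecture.
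\end{abstract}

\maketitle
\tableofcontents

%======================================================================
\section{Introduction}

\subsection{Context and motivation}
Call a bounded operator on $\ell^2(I)$ \emph{monomial} if its matrix has at most one nonzero entry in each row and each column. Call a $C^*$-algebra \emph{monomial} if it is isomorphic to one generated by monomial operators on some $\ell^2(I)$. The reduced $C^*$-algebra of a twisted \'etale groupoid is monomial, because a section supported in a bisection acts monomially in the regular representations. By Renault's theorem \cite{Re}, so is every separable $C^*$-algebra with a Cartan subalgebra. Being monomial is thus a very weak way of coming from a discrete dynamical system.

There is much evidence that simple nuclear $C^*$-algebras do come from such systems. Li found a Cartan subalgebra in every classifiable $C^*$-algebra \cite{Li}. Ivanov and Raad \cite{IR} in the stably finite case, and Evington and Sibbel \cite{ES} in the purely infinite case, showed that the groupoid can be taken principal and untwisted. Models also exist beyond classification: Li and Raad constructed them for AH algebras of Villadsen's kind \cite{LRa}, and Keuppens and Mart\'inez for R{\o}rdam's algebra with a finite and an infinite projection \cite{KM}. If every simple separable nuclear $C^*$-algebra had a model, even up to Morita equivalence, the UCT problem would have a positive answer \cite{BL}.

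The obstructions in the literature do not reach this question. Some homogeneous algebras have no Cartan subalgebra, but their stabilizations do \cite[\S2]{LRe}. Reduced free group $C^*$-algebras have no Cartan subalgebra \cite[\S4]{LRe}, but they are groupoid $C^*$-algebras. The obstruction of Buss and Sims \cite{BS} concerns untwisted groupoids only. Buss, Garcia and Pacheco proved that $B(\ell^2)$ is not the reduced $C^*$-algebra of a twisted Hausdorff \'etale groupoid, and asked for a separable example \cite[\S6]{BGP}.

We show that there is an obstruction which is Morita invariant, survives tensor powers, and excludes monomial generators of every kind.

\begin{theorem}[Main theorem]\label{thm:main}
There is a simple, separable, unital AH algebra $A$ with a unique tracial state such that, for every $k\ge1$, no nonzero hereditary subalgebra of $A^{\otimes k}\otimes\K$ is a quotient of an exact monomial $C^*$-algebra.
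\end{theorem}

Being an AH algebra, $A$ is nuclear and satisfies the UCT. In particular, none of the hereditary subalgebras in the theorem is itself monomial. Recall that a maximal abelian subalgebra (masa) is \emph{regular} if its normalizers generate the ambient algebra. No conditional expectation is required.

\begin{corollary}\label{cor:main}
Let $B$ be a separable $C^*$-algebra Morita equivalent to $A^{\otimes k}$ for some $k\ge1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $B$ has no regular masa.
\item $B$ is not the reduced or the full $C^*$-algebra of a twisted \'etale groupoid, Hausdorff or not.
\item $B$ is not the reduced or the full $C^*$-algebra of a Fell bundle over a discrete group with type~I unit fibre. In particular, it is not a crossed product of a type~I algebra by a twisted partial action of a discrete group.
\item $B$ is not a quotient of the $C^*$-algebra of a discrete amenable group.
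\end{enumerate}
\end{corollary}

The restriction to finite tensor powers is necessary. The infinite tensor power of $A$ is $\JS$-stable by \cite{DT}, hence classifiable, so it has an untwisted principal model by \cite{IR}. The same is true of $A\otimes\JS$.

\subsection{The method of proof}
The algebra $A$ is an inductive limit of endomorphism algebras of vector bundles. Each of these is Morita equivalent to a commutative algebra, so the obstruction is not present in any building block. The connecting maps follow Villadsen's second construction \cite{Vi}: an identity summand, and point evaluations tensored with a new bundle. Systems of this type with very fast dimension growth have recently been used by Toms for uniform property $\Gamma$ \cite{To}, and by Elliott, Li and Niu for the generator problem \cite{ELN}. Our new bundles are flat, with a finite group of symmetries of a Heisenberg group as structure group.

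The limit has irreducible representations $\pi_z$ on one Hilbert space $H=\overline{\bigcup H_m}$, with $\dim H_m<\infty$. Given finitely many elements of $A$, a Borsuk--Ulam argument produces points $z$ at which some $H_d$ reduces all of them. The difficulty is that $d$ depends on the number of elements, which is unbounded, whereas the contradiction must be found at a stage $n$ fixed beforehand. Three ingredients overcome this.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Bounded complexity} (Proposition~\ref{prop:exact} and Lemma~\ref{lem:tame}). In an $N$-dimensional representation of an exact monomial algebra, all monomial elements lie in a union of $\beta(N)$ linear subspaces of a special kind. The number $\beta(N)$ depends on $N$ alone. We call such sets of matrices tame.
\item \emph{Descent} (Proposition~\ref{prop:descent}). If a single tensor, of a size independent of the number of elements, is invariant under a circle group, then tameness passes from $H_m$ to the compressions to $H_{m-1}$. This leads from stage $d$ down to stage $n$.
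\item \emph{An obstruction which tolerates multiplicity} (Theorem~\ref{thm:tower}). At stage $n$, tameness singles out between $1$ and $t$ Lagrangian subspaces of $\F_p^{2t}$. In a hereditary subalgebra ranks can jump, so these Lagrangians can appear and disappear as $z$ moves. Using the Sullivan conjecture, we show that even such a varying choice cannot be equivariant on the set where all the tensors are invariant.
\end{enumerate}

\subsection{Organization}
Part~I contains the tools. Section~\ref{sec:mono} treats monomial operators and tame sets, and Section~\ref{sec:top} proves the topological theorem. Part~II constructs $A$ (Section~\ref{sec:blocks}) and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main} (Section~\ref{sec:proof}).

\subsection{Conventions}
A \emph{$*$-semigroup} is a subset of a $C^*$-algebra closed under products and adjoints. The monomial operators on $\ell^2(I)$ form a $*$-semigroup, and $s^*s$ is diagonal if $s$ is monomial. We write $\tr$ for the normalized trace on a matrix algebra. \'Etale groupoids have locally compact Hausdorff unit spaces. Tensor products of $C^*$-algebras are minimal.

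%======================================================================
\part*{Part I: Foundations}

\section{Monomial operators and tame sets}\label{sec:mono}

\subsection{States with monomial representations}
The following lemma will be used to deduce Corollary~\ref{cor:main}.

\begin{lemma}\label{lem:state}
Let $D$ be an abelian subalgebra of a $C^*$-algebra $B$. Let $\cS\subset B$ be a $*$-semigroup with dense span such that $s^*s\in D$ and $s^*Ds\subset D$ for all $s\in\cS$. Let $\omega$ be a state of $B$ which restricts to a character of $D$, with GNS vector $\xi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every nonzero vector $s\xi$, $s\in\cS$, is a joint eigenvector of $D$.
\item Suppose that every $s\in\cS$ satisfies $\omega(s)=0$ or $s\xi\in\C\xi$. Then $\cS$ acts by monomial operators in some orthonormal basis of the GNS space.
\end{enumerate}
\end{lemma}

\begin{proof}
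(a) Since $ss^*\in D$, we have $(s^*ds)(s^*d's)=(s^*s)(s^*dd's)$ for $d,d'\in D$. So the vector state $d\mapsto\omega(s^*ds)/\omega(s^*s)$ is multiplicative on $D$.

(b) If $s\xi$ and $t\xi$ are not orthogonal, then $s^*t\xi=c\xi$ with $c\ne0$. By (a), $c\,s\xi=(ss^*)t\xi\in\C t\xi$. Thus the nonzero subspaces $\C s\xi$ are lines, any two of which are equal or orthogonal, and they span a dense subspace. Choose a unit vector in each line. Every $s\in\cS$, and also its adjoint, sends each basis vector to a multiple of a basis vector.
\end{proof}

\subsection{Block systems and tame sets}
In this subsection $H$ is a finite-dimensional Hilbert space.

\begin{definition}
A \emph{block system} $\cF$ on $H$ consists of an orthogonal decomposition $H=E_1\oplus\dots\oplus E_c$ into nonzero subspaces and possibly empty sets $\cF_{ji}$ of unitaries $E_i\to E_j$, such that
\[
\T1\subset\cF_{ii},\qquad \cF_{ji}^*=\cF_{ij},\qquad \cF_{kj}\cF_{ji}\subset\cF_{ki}.
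\]
Let $\cM(\cF)$ be the set of operators with at most one nonzero block in each row and column, where a nonzero block in position $(j,i)$ is a multiple of an element of $\cF_{ji}$. A subset of $\End(H)$ is \emph{tame} if it lies in $\cM(\cF)$ for a block system $\cF$ whose groups $\cF_{ii}$ are all virtually abelian.
\end{definition}

The set $\cM(\cF)$ is a $*$-semigroup. For $x\in\cM(\cF)$ the operator $xx^*$ is a scalar on each $E_i$, so all such operators commute.

\begin{lemma}\label{lem:tame}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\cS\subset\End(H)$ be a $*$-semigroup in which the elements $s^*s$ commute. Then $\cS\subset\cM(\cF)$ for a block system $\cF$ with the following property: every non-scalar element of $\cF_{ii}$ is a multiple of $s|_{E_i}$ for some $s\in\cS$ reduced by $E_i$.
\item For every $N$ there is an integer $\beta(N)$ such that, if $\dim H\le N$, every tame set lies in some $\cM(\cF)$ which is a union of $\beta(N)$ linear subspaces and has all $\cF_{ii}/\T$ finite.
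\item The restriction of a tame set to a subspace which reduces it is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $D$ be the abelian algebra generated by $1$ and the elements $s^*s$. It is spanned by $1$ and by positive elements of $\cS$. It contains every positive $x\in\cS$, since $x=(x^*x)^{1/2}$. Hence $s^*Ds\subset D$ for all $s\in\cS$.

Let $e_1,\dots,e_c$ be the minimal projections of $D$, with ranges $E_i$. A block $x=e_jse_i$ satisfies $x^*x\in\C e_i$ and $xx^*\in\C e_j$, so it is zero or a multiple of a unitary $E_i\to E_j$. For $i\ne i'$ we have $(e_jse_i)^*(e_jse_{i'})=0$, so each row of $s$ has at most one nonzero block. Passing to $s^*$ gives the same for columns. Let $\cF_{ji}$ consist of the unitaries proportional to nonzero blocks $e_jse_i$, together with $\T1$ if $i=j$.

(b) Among the block systems with virtually abelian groups for which $\cM(\cF)$ contains the given set, choose one with the largest number of blocks. We claim that every abelian normal subgroup $\Lambda$ of $\cF_{ii}$ consists of scalars.

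Otherwise the joint eigenspaces of $\Lambda$ form a proper decomposition of $E_i$ whose pieces are permuted by $\cF_{ii}$. It transports unambiguously to every $E_j$ with $\cF_{ji}\ne\emptyset$. The restrictions of the unitaries of $\cF$ to the new blocks form a block system $\cF'$ with $\cM(\cF)\subset\cM(\cF')$. Its groups are quotients of subgroups of the old groups, so they are virtually abelian. This contradicts maximality.

A virtually abelian group has an abelian normal subgroup of finite index, so $\cF_{ii}/\T$ is finite. Thus $\cF_{ii}=\T\Delta$, where $\Delta=\cF_{ii}\cap SU(E_i)$ is finite. By Jordan's theorem, $\Delta$ has an abelian normal subgroup of index at most a constant $J(N)$. This subgroup consists of scalars by the claim. Hence $|\cF_{ji}/\T|\le J(N)$ for all $i,j$.

To specify a linear subspace of $\cM(\cF)$, choose for each $i$ either nothing, or an index $j$ and a class in $\cF_{ji}/\T$, with the chosen $j$ distinct. These subspaces cover $\cM(\cF)$. Allowing repetitions, we may take $\beta(N)=(1+NJ(N))^N$.

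(c) Choose $\cF$ as in (b) and put $l=c!\prod_i|\cF_{ii}/\T|$. For $x\in\cM(\cF)$ the operator $x^l$ is a scalar on each $E_i$. So the $*$-semigroup $\cS$ generated by the restricted set satisfies the identity $x^ly^l=y^lx^l$. Taking $l$th roots shows that the elements $s^*s$, $s\in\cS$, commute. The groups provided by (a) satisfy the same identity, and so do their closures. In a connected compact Lie group every element is an $l$th power. Hence these closures have abelian identity components, and the groups are virtually abelian.
\end{proof}

\subsection{Finite-dimensional representations of exact monomial algebras}
We use two theorems. The first is the Tits alternative \cite{Ti}: a subgroup of $GL_N(\C)$ is virtually solvable or contains the free group $F_2$. The second is the following.

\begin{theorem}[{\cite[\S4.3]{Br}}]\label{thm:brown}
Let $C\subset B(\ell^2(I))$ be an exact $C^*$-algebra containing $1$. Let $\varphi$ be a state of $B(\ell^2(I))$ with $\varphi(cx)=\varphi(xc)$ for all $c\in C$ and $x\in B(\ell^2(I))$. Then the GNS representation of the trace $\varphi|_C$ generates an injective von Neumann algebra.
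\end{theorem}

This is proved in \cite{Br} for locally reflexive algebras. Exact algebras are locally reflexive by a theorem of Kirchberg, see \cite[Chapter~9]{BO}.

\begin{proposition}\label{prop:exact}
Let $\cS$ be a $*$-semigroup of monomial operators on $\ell^2(I)$ such that $C^*(\cS)$ is exact. Then $\rho(\cS)$ is tame for every finite-dimensional representation $\rho$ of $C^*(\cS)$.
\end{proposition}

\begin{proof}
We may assume that $\cS$ is closed under scalar multiples. Lemma~\ref{lem:tame}(a) applies to $\rho(\cS)$. Suppose that one of the resulting groups $\cF_{ii}$ is not virtually abelian.

\emph{Step 1: an irreducible piece.} The intersection of $\cF_{ii}$ with the identity component of its closure is dense in that component and is not abelian. So it has an irreducible subspace $V$ with $\dim V>1$. Let $\Lambda\subset U(V)$ be its restriction to $V$. The closure of $\Lambda$ is connected, so every subgroup of finite index in $\Lambda$ is dense in it. Such a subgroup is therefore irreducible. It is not solvable, since a connected compact solvable Lie group is abelian. By the Tits alternative, $\Lambda$ contains free generators $u_1,u_2$ of a copy of $F_2$.

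Let $\cS_V$ be the $*$-semigroup of those $s\in\cS$ for which $V$ reduces $\rho(s)$ and $\rho(s)|_V\in\Lambda$. By Arveson's theorem, the representation of $C^*(\cS_V)$ on $V$ extends to a unital completely positive map
\[
\Psi\colon B(\ell^2(I))\to\End(V).
\]
Then $\Psi(\cS_V)=\Lambda$, and $C^*(1,\cS_V)$ lies in the multiplicative domain of $\Psi$. For $F\subset I$ let $\chi_F$ be the diagonal projection onto $\ell^2(F)$, and put $m(F)=\Psi(\chi_F)$.

\emph{Step 2: each $m(F)$ is zero or invertible.} We adapt Furstenberg's argument for invariant measures on projective space \cite{Fu}. Let $\delta$ be the least rank of a nonzero $m(F)$. For a $\delta$-dimensional subspace $V'\subset V$ put
\[
w(V')=\sup\{\tr m(F):\ m(F)V\subset V'\}.
\]
If $m(F)$ and $m(F')$ have ranges in two distinct $\delta$-dimensional subspaces, then $m(F\cap F')$ has rank less than $\delta$ and so vanishes. By finite additivity, $\sum_{V'}w(V')\le1$. Hence $w$ attains a positive maximum, on a finite set of subspaces.

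Let $s\in\cS_V$ and $u=\Psi(s)$. As $s$ is monomial, for each $F$ there is $F'$ with $s\chi_F=\chi_{F'}s$, and then $m(F')=u\,m(F)u^*$. So $w$ is $\Lambda$-invariant, and a subgroup of finite index in $\Lambda$ preserves a $\delta$-dimensional subspace. By Step~1, $\delta=\dim V$.

\emph{Step 3: a central state.} Let $\EE$ be the diagonal compression on $B(\ell^2(I))$, and put $\varphi=\tr\circ\Psi\circ\EE$. For $s\in\cS_V$ and any operator $x$ we have $\EE(s^*xs)=s^*\EE(x)s$ and $\EE(s^*sx)=s^*s\,\EE(x)$. Hence $\varphi(s^*xs)=\varphi(x)=\varphi(s^*sx)$, and
\[
\varphi(sx)=\varphi(s^*sxs)=\varphi(xs).
\]

We claim that $\varphi(s)=0$ if $\Psi(s)$ is not a scalar. After multiplying $s$ by a phase, we may assume that $a=s+s^*$ has non-scalar image $\Psi(a)$. Choose a real number $c$ strictly between the extreme eigenvalues of $\Psi(a)$. Let $F=\{i\in I:s_{ii}\ne0\}$. For $i\in F$, the $i$th basis vector is an eigenvector of $a$. Split $F$ into $F_+=\{i\in F:a_{ii}\ge c\}$ and $F_-=F\setminus F_+$. Then $\chi_{F_\pm}(a-c)_\mp=0$, so
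\[
m(F_\pm)\,(\Psi(a)-c)_\mp=0 .
\]
The second factors are nonzero, so $m(F_\pm)=0$ by Step~2. Since $\EE(s)$ is supported in $F$, the claim follows.

\emph{Step 4: the contradiction.} Choose $s_1,s_2\in\cS_V$ with $\Psi(s_j)=u_j$, and put $C=C^*(1,s_1,s_2)$. In the GNS representation of the trace $\varphi|_C$ the $s_j$ are unitaries, because $\varphi$ vanishes on $(1-s_j^*s_j)^2$ and $(1-s_js_j^*)^2$. A nontrivial element of $F_2$ is not central, hence not a scalar. By Step~3, every nontrivial reduced word in the $s_j$ has trace zero. So the GNS von Neumann algebra is the free group factor $L(F_2)$, which is not injective. As $C$ is exact, this contradicts Theorem~\ref{thm:brown}.
\end{proof}

\subsection{A criterion for tameness of compressions}
Let $H$ be finite-dimensional, and give $\End(H)$ the Hilbert--Schmidt inner product. For a tuple $T=(T_1,\dots,T_d)$ in $\End(H)$ and an integer $\beta\ge1$, put
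\[
\Theta_\beta(T)=\sum_{i=1}^d|T_i^{\otimes\beta}\rangle\langle T_i^{\otimes\beta}|\ \in\ \End\big(\End(H)^{\otimes\beta}\big),
\]
where $|v\rangle\langle v|$ is the positive operator of rank at most one defined by $v$. The range of $\Theta_\beta(T)$ is the span of the $T_i^{\otimes\beta}$. The group $U(H)$ acts on $\End(H)$ by conjugation, and $\Theta_\beta$ is equivariant. Its target space does not depend on $d$.

\begin{proposition}[Descent]\label{prop:descent}
Let $\dim H\le N$ and $\beta=\beta(N)$. Let $\sq_0,\dots,\sq_k$ be orthogonal projections with sum $1$, and put $u_\lambda=\sum_j\lambda^j\sq_j$ for $\lambda\in\T$. Let $T$ be a tame tuple such that $\Theta_\beta(T)$ is fixed by every $u_\lambda$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The tuple $(\sq_0T_i\sq_0)_i$ is tame on $\sq_0H$.
\item Let $Q\subset U(H)$ be a group which commutes with the $\sq_j$ and fixes $\Theta_\beta(T)$. Then the operators $g\,\sq_1T_i\sq_0T_i^*\sq_1\,g^*$, for $g\in Q$ and $1\le i\le d$, commute with one another.
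\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\cM=\cM(\cF)=V_1\cup\dots\cup V_\beta$ containing $T$, as in Lemma~\ref{lem:tame}(b).

Let $g\in U(H)$ fix $\Theta_\beta(T)$, and put $x=gT_ig^*$. We claim that $x\in\cM$. If not, choose linear functionals $\psi_j$ with $\psi_j(V_j)=0$ and $\psi_j(x)\ne0$. Then $\psi_1\otimes\dots\otimes\psi_\beta$ vanishes on every $T_l^{\otimes\beta}$ but not on $x^{\otimes\beta}$. This is impossible, since $x^{\otimes\beta}$ lies in the range of $\Theta_\beta(T)$.

Applying the claim to $u_\lambda g$, we see that the Laurent polynomial
\[
u_\lambda xu_\lambda^*=\sum_e\lambda^ex_e,\qquad x_e=\sum_j\sq_{j+e}\,x\,\sq_j,
\]
takes its values in $\cM$. One subspace $V_j$ contains these values for infinitely many $\lambda$, so it contains all the coefficients. Thus $x_e\in\cM$ for every $e$.

For (a), take $g=1$. The operators $x_0$ form a tame set reduced by $\sq_0H$, and Lemma~\ref{lem:tame}(c) applies. For (b), take $g\in Q$. The operators $x_1x_1^*$ commute with one another and with $\sq_1$, and $\sq_1x_1x_1^*=g\,\sq_1T_i\sq_0T_i^*\sq_1\,g^*$.
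\end{proof}

%======================================================================
\section{Topology: a Borsuk--Ulam theorem on infinite products}\label{sec:top}

Throughout this section $t\ge1$ is an integer and $p>t$ is an odd prime.

\subsection{Heisenberg groups and Lagrangians}\label{ss:heis}
Put $\zeta=e^{2\pi i/p}$. Define unitaries of order $p$ on $\ell^2(\F_p)$ by
\[
\sX\delta_j=\delta_{j+1},\qquad \sZ\delta_j=\zeta^j\delta_j,\qquad \sS\delta_j=\zeta^{j^2}\delta_j .
\]
Let $\sS'$ be the conjugate of $\sS$ by the Fourier transform which carries $(\sX,\sZ)$ to $(\sZ,\sX^{-1})$. Then $\sS$ commutes with $\sZ$, $\sS'$ commutes with $\sX$, and
\begin{equation}\label{eq:transvection}
\sS\sX\sS^*=\zeta\,\sX\sZ^2,\qquad \sS'\sZ\sS'^*=\zeta\,\sZ\sX^{-2}.
\end{equation}

Let $U=U(p,t)=\ell^2(\F_p)^{\otimes t}$, and let a subscript $i$ indicate the $i$th tensor factor. The $\sX_i$ and $\sZ_i$ generate a finite $p$-group $Q=Q(p,t)$, which acts irreducibly on $U$. Its quotient by the scalars is a vector space $W\cong\F_p^{2t}$, with basis the classes $\mathsf x_i,\mathsf z_i$ of the generators. Commutators define a symplectic form on $W$. Let $\cL$ be the set of its Lagrangian subspaces. It has more than $t$ elements.

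For a positive multiple $e$ of $p$, let $\Gamma=\Gamma(p,t,e)$ be the group generated by $Q$, all $\sS_i$ and $\sS'_i$, and the $e$th roots of unity. It normalizes $Q$, so it acts on $W$ and on $\cL$. It is finite: the kernel of its action on $Q$ consists of scalars whose determinants are $e$th roots of unity.

\begin{lemma}\label{lem:fixedlag}
A Lagrangian fixed by $\sS_i$ contains $\mathsf z_i$. A Lagrangian fixed by $\sS_i'$ does not contain $\mathsf z_i$.
\end{lemma}

\begin{proof}
Let $L$ be fixed by $\sS_i$. If $\mathsf z_i\notin L=L^\perp$, some $v\in L$ is not orthogonal to $\mathsf z_i$. By \eqref{eq:transvection}, $\sS_iv-v$ is then a nonzero multiple of $\mathsf z_i$ lying in $L$, a contradiction. In the same way, a Lagrangian fixed by $\sS'_i$ contains $\mathsf x_i$, which is not orthogonal to $\mathsf z_i$.
\end{proof}

\begin{lemma}\label{lem:lag}
Let $\mathcal U$ be a direct sum of at most $t$ copies of the representation $U$ of $\Gamma$. Call a tuple $h=(h_1,\dots,h_d)$ of positive operators on $\mathcal U$ \emph{admissible} if the $h_i$ have rank at most $t$, are not all zero, and the operators $gh_ig^*$ $(g\in Q,\ i\le d)$ commute. One can assign to each admissible $h$ a set $\cL(h)\subset\cL$ so that:
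\begin{enumerate}[label=\textup{(\alph*)}]
\item $1\le|\cL(h)|\le t$;
\item $\cL(\gamma h\gamma^*)=\gamma\cL(h)$ for $\gamma\in\Gamma$;
\item for each $L\in\cL$, the condition $L\in\cL(h)$ is open in the space of admissible tuples.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D(h)$ be the abelian algebra generated by the $gh_ig^*$, with no unit adjoined. It is nonzero. Its minimal projections have rank at most $t$ and are permuted by $W$. Let $L_f\subset W$ be the stabilizer of a minimal projection $f$.

If $g,g'\in Q$ commute with $f$ and $gg'=\zeta^cg'g$, then determinants on the range of $f$ give $\zeta^{c\operatorname{rank}f}=1$. As $0<\operatorname{rank}f<p$, we get $\zeta^c=1$. So $L_f$ is isotropic. The orbit of $f$ consists of orthogonal projections, so
\[
p^{2t}/|L_f|\le\dim\mathcal U\le tp^t<p^{t+1}.
\]
Hence $L_f$ is Lagrangian. Each orbit has $p^t$ elements, so there are at most $t$ orbits. Since $W$ is abelian, $L_f$ is constant along an orbit. Let $\cL(h)$ be the set of all $L_f$. Then (a) and (b) hold.

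For (c), write $f$ as a real polynomial without constant term in the $gh_ig^*$. If $h'$ is admissible and close to $h$, the same polynomial and functional calculus give a projection $f'\in D(h')$ with $\|f'-f\|<1/2$. Let $g\in Q$ have class outside $L_f$. Then $f$ and $gfg^*$ are orthogonal, so the commuting projections $f'$ and $gf'g^*$ have a product of norm less than $1$. They are therefore orthogonal. Hence a minimal projection of $D(h')$ under $f'$ has stabilizer contained in $L_f$, and so equal to $L_f$.
\end{proof}

\subsection{The Sullivan conjecture}
We work with simplicial sets. For a simplicial set $N$, let $\mathsf RN\subset\F_p[N]$ consist of the linear combinations of simplices with coefficient sum $1$. The Bousfield--Kan $p$-completion $\widehat N$ is the total space of the cosimplicial space $q\mapsto\mathsf R^{q+1}N$ \cite[Chapter~I]{BK}. We use the following properties.
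\begin{enumerate}[label=(C\arabic*)]
\item $\widehat N$ is a Kan complex, functorial in $N$, and there are natural maps $N\to\widehat N\to\mathsf RN$.
\item If $N$ is finite, then $\widehat N$ is naturally a simplicial object in compact Hausdorff spaces. Indeed, every $\mathsf R^{q+1}N$ is finite in each degree, and the $j$-simplices of $\widehat N$ form a closed subset of the product of the finite sets $\operatorname{Hom}(\Delta^q\times\Delta^j,\mathsf R^{q+1}N)$.
\end{enumerate}

\begin{theorem}[Sullivan conjecture \cite{Ca,DMN,La}]\label{thm:sullivan}
Let a finite $p$-group $P$ act on a finite simplicial set $N$, and let $E$ be a contractible free $P$-simplicial set. The natural map
\[
\widehat{N^P}\longrightarrow\Map_P(E,\widehat N),
\]
given by constant maps, is a weak equivalence.
\end{theorem}

We also use a standard lifting property, which is proved by induction over the orbits of cells.
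\begin{enumerate}[label=(C\arabic*),start=3]
\item Let $M\to M'$ be a $G$-equivariant map of Kan complexes which is a weak equivalence. A free $G$-simplicial set which maps equivariantly to $M'$ also maps equivariantly to $M$.
\end{enumerate}

For a finite group $G$, let $EG$ be the contractible free $G$-simplicial set whose $q$-simplices are the elements of $G^{q+1}$.

All our finite targets are nerves of finite posets. Let $K$ be the nerve of the poset of nonempty subsets of $\cL$ with at most $t$ elements. It has dimension $t-1$, and $|K|$ is the space of probability vectors on $\cL$ with at most $t$ nonzero entries.

For an orthogonal representation $R$ of a finite group, choose an invariant polytope with $0$ in its interior. Let $S(R)$ be the nerve of its poset of nonempty proper faces, which is empty if $R=0$. Then $|S(R)|$ is equivariantly homeomorphic to the unit sphere. If a subgroup fixes no nonzero vector, it fixes no simplex of $S(R)$. The join $*$ of nerves is the nerve of the ordinal sum of the posets; it realizes the topological join.

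\subsection{The first obstruction}
The next proof combines Theorem~\ref{thm:sullivan} with the argument behind Lebesgue's covering theorem for the cube. Using a whole diagram of $p$-subgroups in this way is familiar from \cite{JMO}.

\begin{proposition}\label{prop:base}
Let $P$ be a normal $p$-subgroup of $\Gamma=\Gamma(p,t,e)$, let $R$ be an orthogonal representation of $\Gamma$ with $R^P=0$, and put $N=K*S(R)$. There is no $\Gamma$-map $E\Gamma\to\widehat N$.
\end{proposition}

\begin{proof}
\emph{Step 1: a cube of $p$-groups.} Let $\phi$ range over the nonempty faces of $[0,1]^t$, including the whole cube. Let $P_\phi$ be generated by $P$, by $\sS_i$ for each coordinate $i$ which is identically $1$ on $\phi$, and by $\sS'_i$ for each coordinate which is identically $0$. The added generators act on different tensor factors, so $P_\phi$ is a $p$-group. Put
\[
K_\phi=N^{P_\phi}=K^{P_\phi},\qquad M_\phi=\Map_{P_\phi}(E\Gamma,\widehat N).
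\]
Both increase with $\phi$. Theorem~\ref{thm:sullivan} gives weak equivalences $\iota\colon\widehat{K_\phi}\to M_\phi$, compatible with the inclusions.

Define $c\colon|K|\to[0,1]^t$ by $c_i(\nu)=\sum_{L\ni\mathsf z_i}\nu(L)$. A $P_\phi$-invariant subset of $\cL$ with at most $t<p$ elements is fixed pointwise. By Lemma~\ref{lem:fixedlag},
\begin{equation}\label{eq:faces}
c(|K_\phi|)\subset\phi\qquad\text{for every face }\phi.
\end{equation}

\emph{Step 2: a chain map.} Suppose that there is a $\Gamma$-map $\xi\colon E\Gamma\to\widehat N$. It is a vertex of every $M_\phi$. Write $C_*$ for normalized chains with coefficients in $\F_p$, and $D_*$ for the cellular chain complex of the cube. Let $\xi_*$ be the chain map sending each vertex of the cube to $\xi$ and all other faces to $0$.

By induction on $\dim\phi$ we choose $\alpha(\phi)\in C_{\dim\phi}(\widehat{K_\phi})$ and $\eta(\phi)\in C_{\dim\phi+1}(M_\phi)$ with
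\[
\partial\alpha(\phi)=\alpha(\partial\phi),\qquad \partial\eta(\phi)+\eta(\partial\phi)=\iota\alpha(\phi)-\xi_*(\phi).
\]
Suppose this is done for the proper faces of $\phi$. Then $\alpha(\partial\phi)$ is a cycle in $C_*(\widehat{K_\phi})$, and its image under $\iota$ is the boundary of $\eta(\partial\phi)+\xi_*(\phi)$. As $\iota$ is injective on homology, this cycle bounds a chain $\alpha(\phi)$. As $\iota$ is surjective on homology, we can add a cycle to $\alpha(\phi)$ so that $\iota\alpha(\phi)-\eta(\partial\phi)-\xi_*(\phi)$ is a boundary $\partial\eta(\phi)$. This completes the induction. The chain map $\alpha$ preserves augmentations.

By (C1), the natural maps $\widehat{K_\phi}\to\mathsf RK_\phi\subset\F_p[K_\phi]$ extend linearly to compatible augmentation preserving chain maps $C_*(\widehat{K_\phi})\to C_*(K_\phi)$. Composing, we obtain an augmentation preserving chain map $\alpha'\colon D_*\to C_*(K)$ with $\alpha'(\phi)\in C_*(K_\phi)$.

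\emph{Step 3: dimension.} By \eqref{eq:faces}, $c_*\alpha'$ sends every face $\phi$ to a singular chain in $\phi$. The faces are acyclic. By the acyclic carrier theorem, $c_*\alpha'$ is chain homotopic to the usual subdivision map, through a homotopy carried by the faces. It therefore sends the top face to a generator of $H_t([0,1]^t,\partial[0,1]^t;\F_p)\ne0$. But $C_t(K)=0$, since $\dim K=t-1$.
\end{proof}

\subsection{Towers}

\begin{definition}\label{def:tower}
A \emph{tower} for $(p,t)$ is a sequence $(\Gamma_j,P_j,R_j,\kappa_j)_{j\ge0}$ of the following data:
\begin{itemize}
\item finite groups $\Gamma_j$, with $\Gamma_0=\Gamma(p,t,e)$ for some $e$;
\item normal $p$-subgroups $P_j\subset\Gamma_j$;
\item finite-dimensional orthogonal representations $R_j$ of $\Gamma_{\le j}=\Gamma_0\times\dots\times\Gamma_j$;
\item integers $\kappa_j\ge1$.
\end{itemize}
Let $E_j$ be the $\kappa_j$-skeleton of $E\Gamma_j$. Let $R_j'$ be the orthogonal complement of $R_j^{P_j}$; it is invariant because $P_j$ is normal. Put
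\[
N_j=K*S(R_0')*\dots*S(R_j').
\]
The tower is \emph{obstructed at level $j$} if there is no $\Gamma_{\le j}$-map $E_0\times\dots\times E_j\to\widehat{N_j}$. This condition involves only the data of index at most $j$.
\end{definition}

\begin{theorem}\label{thm:tower}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose the data of index at most $j$ are given, except for $\kappa_j$, and are obstructed at all levels below $j$. Then they are obstructed at level $j$ for all sufficiently large $\kappa_j$.
\item Suppose a tower is obstructed at every level. Let $\prod_j\Gamma_j$ act on $Y=\prod_j|E_j|$, let $f_j\colon Y\to R_j$ be continuous equivariant maps, and put
\[
Z=\{y\in Y:\ f_j(y)\text{ is fixed by }P_j\text{ for every }j\}.
\]
There is no family $(O_L)_{L\in\cL}$ of relatively open subsets of $Z$ such that $gO_L=O_{g_0L}$ for all $g=(g_j)$, and every point of $Z$ lies in at least one and at most $t$ of the sets $O_L$.
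\end{enumerate}
\end{theorem}

\begin{proof}
(a) Put $E'=E_0\times\dots\times E_{j-1}$. We first show that there is no $\Gamma_{\le j}$-map $E'\times E\Gamma_j\to\widehat{N_j}$. For $j=0$ this is Proposition~\ref{prop:base}. For $j\ge1$, such a map would have as its adjoint a $\Gamma_{\le j-1}$-map
\[
E'\to\Map_{P_j}(E\Gamma_j,\widehat{N_j}).
\]
Now $N_j^{P_j}=N_{j-1}$. By Theorem~\ref{thm:sullivan}, the natural $\Gamma_{\le j-1}$-map from $\widehat{N_{j-1}}$ to this mapping space is a weak equivalence. By (C3) there would be a $\Gamma_{\le j-1}$-map $E'\to\widehat{N_{j-1}}$, contrary to the hypothesis.

By (C2), for each value of $\kappa_j$ the $\Gamma_{\le j}$-maps $E'\times E_j\to\widehat{N_j}$ form a compact Hausdorff space under pointwise convergence. We have just seen that the inverse limit of these spaces, as $\kappa_j\to\infty$, is empty. Hence they are empty for all large $\kappa_j$.

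(b) Suppose that such a family exists. Choose an invariant metric on $Y$, and define
\[
\nu\colon Y\to\R^{\cL},\qquad \nu_L(y)=\min\{1,\operatorname{dist}(y,Z\setminus O_L)\}.
\]
Let $\theta(y)$ be the $(t+1)$st largest coordinate of $\nu(y)$, and put $\nu'_L(y)=\max\{0,\nu_L(y)-\theta(y)\}$. Then $\nu'$ is continuous and equivariant. Its values have at most $t$ nonzero entries, so they lie in the cone $\R_{\ge0}|K|$. For $y\in Z$ we have $\theta(y)=0$ and $\nu'(y)\ne0$.

Let $f_j'$ be the component of $f_j$ in $R'_j$. The maps $\nu',f'_0,f'_1,\dots$ have no common zero. By compactness, $(\nu',f_0',\dots,f'_j)$ has no zero for some $j$. Normalizing it gives an equivariant map $Y\to|N_j|$. Fixing the coordinates after the $j$th, we get a $\Gamma_{\le j}$-map
\[
|E_0\times\dots\times E_j|\to|N_j|\to|\widehat{N_j}|.
\]
Its adjoint maps $E_0\times\dots\times E_j$ to the singular complex of $|\widehat{N_j}|$. The natural map from $\widehat{N_j}$ to this complex is a weak equivalence. By (C3), the tower is not obstructed at level $j$, a contradiction.
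\end{proof}

%======================================================================
\part*{Part II: The construction}

\section{The building blocks}\label{sec:blocks}

\subsection{The order of the choices}\label{ss:choices}
Stage $m$ consists of a finite group $G_m=\Gamma_1\times\dots\times\Gamma_m$, a finite free $G_m$-complex $X_m=Y_1\times\dots\times Y_m$ with a fixed metric, and a finite-dimensional unitary representation $H_m$ of $G_m$. The building block is
\[
A_m=\{a\in C(X_m,\End(H_m)):\ a(gx)=g\,a(x)g^*\text{ for all }g\in G_m,\ x\in X_m\}.
\]
It is the endomorphism algebra of the vector bundle $X_m\times_{G_m}H_m$ over the finite complex $X_m/G_m$. Its irreducible representations are the evaluations $\ev_x$ on $H_m$. We start with $X_0$ a point and $H_0=\C$. Given stage $m-1$, we proceed as follows.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Evaluation points.} Choose a nonempty finite set $F_m\subset X_{m-1}$ whose projection to $X_j$ is $1/m$-dense for each $j<m$. Put $V_m=\bigoplus_{x\in F_m}H_{m-1}$.
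\item \emph{The Hilbert space.} Put $t_m=m^2(\dim V_m)^m$, and choose an odd prime $p_m>t_m$. Put $U_m=U(p_m,t_m)$ and
\[
H_m=H_{m-1}\oplus(V_m\otimes U_m).
\]
\item \emph{The group.} Put $\beta_m=\beta\big(m(\dim H_m)^m\big)$, and choose $l_m$ with $2^{l_m}>2m\beta_m$. Let
\[
\Gamma_m=\Gamma\big(p_m,t_m,(p_1\cdots p_m)^{l_m}\big).
\]
An element $(g,\gamma)\in G_{m-1}\times\Gamma_m$ acts on $H_m$ by $g\oplus(1\otimes\gamma)$.
\item \emph{Test representations.} For $1\le k\le n\le m$, put $\cH_m^{n,k}=\C^n\otimes H_m^{\otimes k}$ and
\[
R_m^{n,k}=\End\big(\End(\cH_m^{n,k})^{\otimes\beta_m}\big)\ \oplus\ \End(\cH_m^{n,k})^{\oplus m}.
\]
We regard this as a real representation of $\Gamma_n\times\dots\times\Gamma_m$. For $n<m$, let $P_m^n\subset\Gamma_m$ be the group of $p_n^{l_m}$th roots of unity. Let $P_m^m$ be generated by $Q(p_m,t_m)$ and the $p_m^{l_m}$th roots of unity.
\item \emph{The dimension.} For each pair $k\le n\le m$, the data $(\Gamma_j,P_j^n,R_j^{n,k},\kappa_j)_{n\le j\le m}$ form the beginning of a tower for $(p_n,t_n)$, indexed from $n$ instead of $0$. Only $\kappa_m$ is still undetermined. By induction and Theorem~\ref{thm:tower}(a), we can choose $\kappa_m$ so that these finitely many towers are obstructed at level $m$. Let $Y_m$ be the realization of the $\kappa_m$-skeleton of $E\Gamma_m$.
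\item \emph{The connecting map.} Define the unital injective homomorphism $A_{m-1}\to A_m$ which sends $a$ to the function
\begin{equation}\label{eq:connecting}
(x,y)\longmapsto a(x)\oplus\Big(\Big(\bigoplus_{x'\in F_m}a(x')\Big)\otimes1_{U_m}\Big),\qquad (x,y)\in X_{m-1}\times Y_m.
\end{equation}
This function is equivariant by (3).
\end{enumerate}
Every choice depends only on earlier ones. Put $A=\varinjlim A_m$, and regard each $A_m$ as a subalgebra of $A$.

\subsection{Simplicity, traces and representations}

\begin{lemma}\label{lem:simple}
$A$ is a simple, separable, unital AH algebra with a unique tracial state.
\end{lemma}

\begin{proof}
A nonzero $a\in A_j$ is nonzero on an open subset of $X_j$, and for large $m$ the projection of $F_m$ meets this set. The value of $a\in A_{m-1}$ at $x'$ contains its value at the projection of $x'$ as a summand. By \eqref{eq:connecting}, $a$ is nonzero at every point of $X_m$, so it is full in $A_m$. Every nonzero ideal of $A$ meets some $A_j$ nontrivially, so $A$ is simple.

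Each $A_m$ has tracial states, so $A$ has one. The tracial states of $A_m$ are averages of the normalized fibre traces. The non-constant summand of \eqref{eq:connecting} has relative dimension at most $1/p_m$. So two tracial states of $A$ differ by at most $2\|a\|/p_m$ on $a\in A_{m-1}$. Since $p_m\to\infty$, they are equal.
\end{proof}

Let $H$ be the completion of $\bigcup_mH_m$. The group $\prod_m\Gamma_m$ acts on $H$ and on $X=\prod_mY_m$. For $z\in X$ and $a\in A_j$, let $\pi_z(a)$ be the operator whose restriction to $H_m$, for each $m\ge j$, is the value of $a\in A_m$ at $(z_1,\dots,z_m)$. This is consistent by \eqref{eq:connecting}, and it defines a representation $\pi_z$ of $A$ on $H$.

\begin{lemma}\label{lem:reps}
Each $\pi_z$ is irreducible. For every $a\in A$ the map $z\mapsto\pi_z(a)$ is norm continuous, and $\pi_{gz}(a)=g\,\pi_z(a)g^*$.
\end{lemma}

\begin{proof}
The subspace $H_m$ reduces $\pi_z(A_m)$, which acts on it irreducibly. So an operator commuting with $\pi_z(A)$ has a scalar compression to every $H_m$, and is a scalar. For $a\in A_j$, the restriction of $\pi_z(a)$ to $H_j^\perp$ does not depend on $z$ and commutes with the group. This gives the other two assertions on $A_j$, and by density on $A$.
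\end{proof}

%======================================================================
\section{Completing the proof}\label{sec:proof}

\subsection{Reduction to a matrix algebra over $A^{\otimes k}$}

\begin{lemma}\label{lem:reduction}
Suppose that a nonzero hereditary subalgebra of $A^{\otimes k}\otimes\K$ is a quotient of an exact monomial $C^*$-algebra. Then there are $r\ge1$, a nonzero hereditary subalgebra $B\subset M_r(A^{\otimes k})$ and a set $\cS\subset B$ with dense span, such that every finite subset of $\cS$ has tame image in every finite-dimensional representation of the $C^*$-algebra that it generates.
\end{lemma}

\begin{proof}
Let $C\subset B(\ell^2(I))$ be the monomial algebra and $\psi$ the quotient map. The set $\cS'$ of all monomial operators in $C$ is a $*$-semigroup with dense span. Choose $s\in\cS'$ with $\|\psi(s)\|=1$. Put $b=\psi(s^*s)$ and $c=(s^*s-\frac12)_+$. Then $c$ is diagonal, so $c\,\cS'c$ consists of monomial operators. Its image under $\psi$ spans a dense subspace of the nonzero hereditary subalgebra generated by $(b-\frac12)_+$. This image has the tameness property in the statement: lift a finite subset to $c\,\cS'c$, and apply Proposition~\ref{prop:exact} to the $*$-semigroup generated by the lifts.

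Choose $r$ and a positive $b'\in M_r(A^{\otimes k})$ with $\|b-b'\|<\frac12$. By \cite[Lemma~2.2]{KR} there is $v$ with $(b-\frac12)_+=vb'v^*$. The element $x=b'^{1/2}v^*$ satisfies $x^*x=(b-\frac12)_+$ and $xx^*\in M_r(A^{\otimes k})$. The hereditary subalgebras generated by $x^*x$ and $xx^*$ are isomorphic, by polar decomposition. Let $B$ be the second, and transport $\psi(c\,\cS'c)$ to it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:simple}, it suffices to show that $r$, $B$ and $\cS$ as in Lemma~\ref{lem:reduction} cannot exist. Suppose that they do. For $n\ge r$ we regard $B$ as a hereditary subalgebra of $M_n(A^{\otimes k})$. Let $\Pi_z=\mathrm{id}\otimes\pi_z^{\otimes k}$ be the representation of $M_n(A^{\otimes k})$ on $\C^n\otimes H^{\otimes k}$. By Lemma~\ref{lem:reps}, it is irreducible and depends continuously and equivariantly on $z$.

Write $\cH_m=\cH_m^{n,k}=\C^n\otimes H_m^{\otimes k}$. Let $\lambda\in\T$ act on $H_m$ by $1$ on $H_{m-1}$ and by $\lambda$ on $V_m\otimes U_m$. We call the induced action on $\cH_m$ the \emph{$m$th circle}. It extends the action of the scalars in $\Gamma_m$. Its weights are $0,\dots,k$, and its weight zero space is $\cH_{m-1}$.

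\emph{Step 1: the choice of $n$.} Let $\sq_0,\sq_1$ be the projections onto the weight spaces of weights $0$ and $1$ for the $n$th circle on $\cH_n$. Fix a positive $b\in B$ with $\|b\|=1$. We claim that, for all large $n$,
\begin{equation}\label{eq:nonzero}
\Pi_z(b)\sq_0\ne0\quad\text{and}\quad\sq_1\Pi_z(b)\ne0\qquad\text{for every }z\in X.
\end{equation}
Choose $a\in M_r(A_j^{\otimes k})$ with $\|a-b\|<\frac14$. Then $(\mathrm{id}\otimes\ev_{x_1}\otimes\dots\otimes\ev_{x_k})(a)$ has norm greater than $\frac12$ on a nonempty open subset of $X_j^k$. For $n\ge j+2$, both $H_{n-1}$ and $V_n\otimes U_n$ reduce $\pi_z(A_j)$. Each of them contains $\ev_x$ as a subrepresentation for all $x$ in a $\frac1{n-1}$-dense subset of $X_j$. So for large $n$ both $\sq_0\Pi_z(a)\sq_0$ and $\sq_1\Pi_z(a)\sq_1$ have norm greater than $\frac12$, and the claim follows.

Fix such an $n\ge\max\{r,k\}$, and write $p=p_n$, $t=t_n$ and $Q=Q(p,t)$. By the choice of $t_n$, the rank of $\sq_0$ is at most $t$. As a representation of $\Gamma_n$, the space $\sq_1\cH_n$ is a sum of
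\[
nk(\dim H_{n-1})^{k-1}\dim V_n\le t
\]
copies of $U_n$.

\emph{Step 2: finitely many elements.} Let $z\in X$. By \eqref{eq:nonzero} and irreducibility, there is $a\in M_n(A^{\otimes k})$ with $\sq_1\Pi_z(bab)\sq_0\ne0$. Since $bab\in B$, some $s\in\cS$ has $\sq_1\Pi_z(s)\sq_0\ne0$. By compactness there are $s_1,\dots,s_d\in\cS$, with $d\ge n$, such that
\begin{equation}\label{eq:cover}
\text{for every }z\in X\text{ there is }i\le d\text{ with }\sq_1\Pi_z(s_i)\sq_0\ne0 .
\end{equation}

\emph{Step 3: the test maps.} Fix the first $n-1$ coordinates of $z$, and let the others range over $Y=\prod_{m\ge n}Y_m$. For $m\ge n$, let $T^{(m)}(z)$ be the tuple of compressions of $\Pi_z(s_1),\dots,\Pi_z(s_d)$ to $\cH_m$. Define $f_m\colon Y\to R_m^{n,k}$ by
\[
f_m(z)=\begin{cases}
\big(\Theta_{\beta_m}(T^{(m)}(z)),\ 0\big),& n\le m\le d,\\[2pt]
\big(0,\ T^{(m)}(z)\big),& m>d,
\end{cases}
\]
where in the second line the $d$-tuple is extended by zeros to an $m$-tuple. These maps are continuous and equivariant for $\prod_{m\ge n}\Gamma_m$. Let $Z\subset Y$ be the set where $f_m(z)$ is fixed by $P_m^n$ for every $m\ge n$.

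The weights of the $m$th circle on $R_m^{n,k}$ have absolute value at most $2m\beta_m<p^{l_m}$. The group $P_m^n$ contains a scalar of order $p^{l_m}$. Hence, for $z\in Z$, the vector $f_m(z)$ is fixed by the whole $m$th circle.

\emph{Step 4: descent.} Let $z\in Z$. For $m>d$, the operators of $T^{(m)}(z)$ commute with the $m$th circle, so $\cH_{m-1}$ reduces them. Thus, for $\xi\in\cH_d$, the vectors $\Pi_z(s_i)\xi$ and $\Pi_z(s_i)^*\xi$ have no component in $\cH_m\ominus\cH_{m-1}$ for any $m>d$. So $\cH_d$ reduces $\Pi_z(C^*(s_1,\dots,s_d))$. By Lemma~\ref{lem:reduction}, $T^{(d)}(z)$ is tame.

Now apply Proposition~\ref{prop:descent}(a) successively for $m=d,d-1,\dots,n+1$. It shows that $T^{(n)}(z)$ is tame.

\emph{Step 5: Lagrangians.} For $z\in Z$ define positive operators on $\sq_1\cH_n$ by
\[
h_i(z)=\sq_1\Pi_z(s_i)\,\sq_0\,\Pi_z(s_i)^*\sq_1\qquad(1\le i\le d).
\]
They have rank at most $t$ by Step~1, and they are not all zero by \eqref{eq:cover}. The tensor $\Theta_{\beta_n}(T^{(n)}(z))$ is fixed by the $n$th circle and by $Q\subset P_n^n$. By Proposition~\ref{prop:descent}(b), all $Q$-conjugates of the $h_i(z)$ commute. So $h(z)$ is admissible in the sense of Lemma~\ref{lem:lag}.

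The tuple $h(z)$ is continuous in $z$, and $h(gz)=g_nh(z)g_n^*$ for $g\in\prod_{m\ge n}\Gamma_m$. By Lemma~\ref{lem:lag}, the sets
\[
O_L=\{z\in Z:\ L\in\cL(h(z))\}
\]
are relatively open, satisfy $gO_L=O_{g_nL}$, and cover each point of $Z$ at least once and at most $t$ times. But the tower $(\Gamma_m,P_m^n,R_m^{n,k},\kappa_m)_{m\ge n}$ is obstructed at every level, by choice (5) of Section~\ref{ss:choices}. This contradicts Theorem~\ref{thm:tower}(b).\qed

\subsection{Proof of Corollary~\ref{cor:main}}
By \cite{BGR}, $B$ is isomorphic to a nonzero hereditary subalgebra of $A^{\otimes k}\otimes\K$. So $B$ and its nonzero hereditary subalgebras are simple and nuclear, and by Theorem~\ref{thm:main} none of them is monomial.

(a) Let $D=C_0(\Omega)$ be a regular masa in $B$. We use a generic point of $\Omega$, as in \cite{EP}. Choose a countable $*$-semigroup $\cS$ of normalizers with dense span. For $s\in\cS$ we have $s^*s\in D$ \cite[Proposition~2.1]{Pi}. There is a partial homeomorphism $\alpha_s$ of $\Omega$, with domain $\{s^*s>0\}$, such that $s^*ds=(d\circ\alpha_s)s^*s$ for all $d\in D$ \cite{Re}. The fixed set of $\alpha_s$ is locally closed, so its non-interior points form a nowhere dense set. By Baire's theorem there is $u\in\Omega$ which is interior to each of these fixed sets that contains it. Extend evaluation at $u$ to a state $\omega$ of $B$, with GNS vector $\xi$.

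Suppose that $\omega(s)\ne0$. By Lemma~\ref{lem:state}(a), $s\xi$ is an eigenvector of $D$, with character $\alpha_s(u)$. It is not orthogonal to $\xi$, so $\alpha_s(u)=u$. Choose $c\in D$ with $c(u)=1$, supported in the fixed set of $\alpha_s$. For $d\in D$,
\[
(dsc-scd)^*(dsc-scd)=|c|^2\,|d\circ\alpha_s-d|^2\,s^*s=0 .
\]
By maximality $sc\in D$, so $s\xi=sc\,\xi\in\C\xi$. By Lemma~\ref{lem:state}(b) and simplicity, $B$ is monomial, a contradiction.

(b) The reduced $C^*$-algebra of a twisted \'etale groupoid $G$ acts faithfully on the $\ell^2$-sections of the associated line bundle over the discrete set $G$. Choose a unit vector in each fibre. The sections supported in bisections generate the algebra, and they are monomial in this basis. If the full $C^*$-algebra is simple, it equals the reduced one.

(c) Let $(B_g)$ be the Fell bundle, and let $\EE\colon B\to B_1$ be the conditional expectation onto the unit fibre, which vanishes on the other fibres. As $B_1$ is nonzero and of type~I, it contains a nonzero positive $c$ such that $D=\overline{cB_1c}$ is abelian \cite[\S6.1]{Ped}. The $*$-semigroup $\cS=\bigcup_gcB_gc$ has dense span in $\overline{cBc}$, and it satisfies $s^*s\in D$ and $s^*Ds\subset D$. Let $\omega$ be the composite of $\EE$ with a character of $D$. If $s\in\cS$ and $\omega(s)\ne0$, then $s\in D$. By Lemma~\ref{lem:state}(b) and simplicity, the hereditary subalgebra $\overline{cBc}$ is monomial, a contradiction.

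(d) The $C^*$-algebra of a discrete amenable group is nuclear and is generated by the permutation operators of the regular representation. So Theorem~\ref{thm:main} applies directly.\qed

\begin{remark}
Since the result is Morita invariant, it also excludes twisted groupoids which are merely equivalent to second countable \'etale ones, such as holonomy groupoids of foliations. We do not know whether $A$ is Morita equivalent to the $C^*$-algebra of a general twisted locally compact groupoid. The theorem leaves the UCT problem open, since $A$ satisfies the UCT. It shows that a general construction of \'etale models needs some hypothesis beyond simplicity, nuclearity and the UCT, such as $\JS$-stability, even if one may first pass to any Morita equivalent algebra.
\end{remark}

\end{document}
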